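\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}

\title{Replica symmetry of the mean field traveling salesman problem at every positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 82B44. Secondary: 60C05, 90C27}
\keywords{Traveling salesman problem, random matching, cavity method, free energy, overlap}

\begin{document}

\begin{abstract}
Suppose that the edges of a complete graph have independent random lengths of pseudo-dimension $d>0$. We calculate the limiting free energy of the Gibbs measure on Hamilton cycles at every positive temperature, confirming the cavity prediction made by M\'ezard and Parisi in 1986. We prove that the cavity equation has a unique solution, and that the overlap of two Gibbs tours concentrates at an explicit constant, with exponentially small exceptional Gibbs probability. The same results hold for directed tours and for perfect matchings of complete graphs and complete bipartite graphs. In the last case, the free energy was recently found by Shkrob. As an application, we count tours of a prescribed length.
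\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the complete graph $K_n$, and assign to its edges independent copies $\ell_e$ of a random variable $\ell$ with values in $[0,\infty)$ such that
\begin{equation}\label{eq:law}
\lim_{s\downarrow0}s^{-d}\,\PP(\ell\le s)=1.
\end{equation}
The number $d>0$ is called the pseudo-dimension. The nearest neighbors of a vertex are at distance of order $n^{-1/d}$. Given an inverse temperature $\beta>0$, we therefore set
\[
x_e=n^{1/d}\ell_e,\qquad w_e=e^{-\beta x_e}.
\]
A set $H$ of edges has length $\LL(H)=\sum_{e\in H}x_e$ and weight $w(H)=\prod_{e\in H}w_e$. The partition function and the Gibbs measure of the mean field traveling salesman problem are
\begin{equation}\label{eq:gibbs}
Z_n=\sum_H w(H),\qquad \mu_n(H)=\frac{w(H)}{Z_n},
\end{equation}
where $H$ ranges over the Hamilton cycles, or tours, of $K_n$.

Vannimenus and M\'ezard \cite{VM} and Kirkpatrick and Toulouse \cite{KT} studied this model as an analogue of a spin glass. M\'ezard and Parisi \cite{MP86a,MP86b} solved it nonrigorously under the hypothesis of replica symmetry, according to which $\mu_n$ does not split into macroscopically different states. To describe their solution, let $x_1<x_2<\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity
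\[
\nu(dx)=d\,x^{d-1}\,dx,
\]
and let $Y',Y_1,Y_2,\dots$ be independent copies of a positive random variable $Y$, independent of $Y$ and of the process. The cavity equation is the identity in distribution
\begin{equation}\label{eq:tsp}
Y\stackrel{\rm law}{=}\frac{\sum_i a_i}{\sum_{i<j}a_ia_j},\qquad a_i=e^{-\beta x_i}Y_i.
\end{equation}

The zero temperature part of this theory, developed further in \cite{KM}, has been confirmed. Aldous \cite{A} treated the assignment problem for $d=1$. W\"astlund found the limiting length of the optimal tour, first for $d=1$ \cite{W1} and then for $d\ge1$ \cite{W2}. Less is known at positive temperature. Talagrand \cite{T} treated a version of the assignment problem at high temperature. Recently, Shkrob \cite{Sh} obtained the free energy of the bipartite assignment problem for all $d$ and $\beta$, along with uniqueness for its cavity equation, concentration of the cost, and the number of near-optimal assignments. We know of no earlier proof of the prediction for tours at a positive temperature, or of concentration of the overlap at all temperatures in any of these models.

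\begin{thm}[Informal statement of Theorems \ref{thm:rde}, \ref{thm:free} and \ref{thm:overlap}]
For all $d>0$ and $\beta>0$, equation \eqref{eq:tsp} has a unique solution, and
\[
\frac1n\log Z_n\longrightarrow
\EE\log\sum_{i<j}a_ia_j-\frac12\int\EE\log(1+e^{-\beta x}YY')\,\nu(dx)
\]
in probability. Moreover, two tours chosen independently according to $\mu_n$ have $qn+o(n)$ common edges, where
\[
q=\frac12\int\EE\left[\left(\frac{e^{-\beta x}YY'}{1+e^{-\beta x}YY'}\right)^2\right]\nu(dx)\in(0,1).
\]
\end{thm}

Our approach uses a regularization parameter $t>0$, which allows vertices to have degree less than two. For fixed $t$, the model is of the kind studied by Salez \cite{Sa}, and we use his monotonicity and mass transport arguments. The main work is the passage to $t=0$, which has three parts. First, we bound the solutions of the cavity equation uniformly in $t$, and prove uniqueness at $t=0$ by comparing the minimum and the maximum of two solutions. Second, we convert a typical regularized configuration into a tour at negligible cost. This step is in the tradition of the patching arguments of Karp \cite{K} and Frieze \cite{F}. Third, we show that the edge probabilities are stable under arbitrary small changes of the weights, uniformly in $t$. The relevant inequality is a quantitative form of the concavity of the Bethe entropy, which Vontobel \cite{V} discovered for perfect matchings.

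Section 2 is devoted to the cavity equation. In Section 3, we calculate the free energy for tours and for three related models. Section 4.1 shows that all bounded linear statistics concentrate under $\mu_n$, and Section 4.2 deduces the results about overlap and length. Examples are collected in Section 5. Finally, in Section 6, we count tours of a prescribed length and show that the free energy is continuously differentiable in $\beta$.

\section{The cavity equation and the Bethe functional}

We fix $k\in\{1,2\}$. Tours correspond to $k=2$ and matchings to $k=1$. Given $t\ge0$ and a summable family $a=(a_i)$ of nonnegative numbers, we set
\[
E_0=1,\qquad E_1(t;a)=t+\sum_ia_i,\qquad
E_2(t;a)=\frac12\Bigl(E_1(t;a)^2-\sum_ia_i^2\Bigr).
\]
We always assume that $t>0$ or that infinitely many $a_i$ are positive. Then $E_k$ is the normalizing constant of the probability distribution
\begin{equation}\label{eq:local}
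P(S)=\frac1{E_k(t;a)}\frac{t^{k-|S|}}{(k-|S|)!}\prod_{i\in S}a_i
\end{equation}
on sets $S$ of at most $k$ indices. We write $\sigma(s)=s/(1+s)$ and
\[
R(t;a)=\frac{E_{k-1}(t;a)}{E_k(t;a)},\qquad p_i(t;a)=\sigma\bigl(a_iR(t;a^{(i)})\bigr),
\]
where $a^{(i)}$ is obtained by omitting $a_i$. The function $R$ is continuous for the $\ell^1$ norm.

\begin{lem}\label{lem:R}
The following statements hold.
\begin{enumerate}
\item $R$ is homogeneous of degree $-1$ in $(t,a)$ and strictly decreasing in each variable. For $t>0$,
\[
\frac{t^2}{2E_1^4}\le-\frac{\partial R}{\partial a_i}\le\frac4{t^2}.
\]
\item $k/E_1\le R\le\min\{k/t,k/a_{[k]}\}$, where $a_{[k]}$ is the $k$th largest term of $a$.
\item $p_i=P(i\in S)$ and $\sum_ip_i=k-tR$.
\item For $t>0$, we have $\|p(t;a)-p(t;a')\|_1\le(8/t)\|a-a'\|_1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k=1$, we have $1/R=E_1$. For $k=2$, we have $2/R=E_1-\sum a_i^2/E_1$, so
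\[
\frac{\partial}{\partial a_i}\frac2R=\Bigl(1-\frac{a_i}{E_1}\Bigr)^2+\sum_{j\ne i}\frac{a_j^2}{E_1^2},\qquad
\frac{\partial}{\partial t}\frac2R=1+\sum_j\frac{a_j^2}{E_1^2}.
\]
This gives monotonicity and the lower bound in (2). The upper bounds in (2) follow by setting equal to zero either all the $a_i$, or all variables except the $k$ largest $a_i$. In both cases $t^2/(2E_1^2)\le\partial(1/R)/\partial a_i\le1$, which completes (1).

The relation $E_k(t;a)=E_k(t;a^{(i)})+a_iE_{k-1}(t;a^{(i)})$ gives $p_i=P(i\in S)$. The mean of $k-|S|$ is $t\,\partial_t\log E_k=tR$, proving (3). Finally, $a_j\,\partial p_i/\partial a_j$ is the covariance of the events $i\in S$ and $j\in S$. The sum over $i$ of the absolute values of these covariances is at most $2kp_j\le8a_j/t$.
\end{proof}

A random variable $Y\ge0$ is called \emph{admissible} if $\EE(\log^+Y)^d<\infty$. We write $a(Y)=(e^{-\beta x_i}Y_i)_i$, with $x_i$ and $Y_i$ as in the introduction. Since
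\begin{equation}\label{eq:logbound}
\int\min\{e^{-\beta x}y,1\}\,\nu(dx)\le C(1+\log^+y)^d,
\end{equation}
the family $a(Y)$ is almost surely summable when $Y$ is admissible. Otherwise, infinitely many of its terms exceed $1$. The \emph{cavity equation} is
\begin{equation}\label{eq:rde}
Y\stackrel{\rm law}{=}R(t;a(Y)),
\end{equation}
and a solution is understood to be positive and admissible. For $k=2$ and $t=0$, this is \eqref{eq:tsp}.

We record two consequences of the Mecke formula for Poisson processes. First, define a symmetric function of two distributions by
\[
B(Y,V)=\int\EE\,\sigma(e^{-\beta x}YV)\,\nu(dx),
\]
with $Y$ and $V$ taken independent. Lemma \ref{lem:R}(3) yields the \emph{mass identity}
\begin{equation}\label{eq:mass}
B\bigl(Y,R(t;a(Y))\bigr)=k-t\,\EE R(t;a(Y)).
\end{equation}
Here $Y$ is admissible, and when $t=0$ it is positive and the last term is absent.

Second, suppose that $Y^{(m)}\to Y$ almost surely, and that the variables $(\log^+Y^{(m)})^d$ are uniformly integrable. Attach independent copies of the entire sequence to the points $x_i$. By \eqref{eq:logbound}, the mean of $\sum_i\min\{|a_i(Y^{(m)})-a_i(Y)|,1\}$ tends to zero. Hence
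\begin{equation}\label{eq:cont}
\|a(Y^{(m)})-a(Y)\|_1\to0\quad\text{in probability}.
\end{equation}

Let $\mathcal T$ be the rooted tree in which the edges from each vertex to its children have lengths given by an independent Poisson process of intensity $\nu$. For $t>0$, set $Y^0=0$ at all vertices. Define $Y^{r+1}$ at a vertex to be $R(t;(e^{-\beta x_i}Y_i^r)_i)$, where $i$ ranges over its children. The next result and its proof adapt \cite[Sections 3 and 4]{Sa}.

\begin{prop}\label{prop:tree}
For $t>0$, the values $Y^r$ at the root converge almost surely to a variable $Y_t\in(0,k/t]$ that solves \eqref{eq:rde}. Moreover,
\begin{equation}\label{eq:lip}
|\log Y_s-\log Y_t|\le|\log s-\log t|,\qquad s,t>0.
\end{equation}
\end{prop}

\begin{proof}
By monotonicity, $Y^{2r}\uparrow Y^-$ and $Y^{2r+1}\downarrow Y^+$, where $0<Y^-\le Y^+\le k/t$. The variables $Y^\pm$ are distributed like $R(t;a(Y^\mp))$. Thus \eqref{eq:mass} gives
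\[
k-t\EE Y^+=B(Y^-,Y^+)=k-t\EE Y^-,
\]
and so $Y^-=Y^+$. By Lemma \ref{lem:R}(1), changing every argument of $R$ by a factor in $[1/c,c]$ changes $R$ by such a factor. Therefore \eqref{eq:lip} holds for each iterate $Y^r$, $r\ge1$, and for the limit.
\end{proof}

The \emph{Bethe functional} is
\begin{equation}\label{eq:bethe}
\Phi_t=\EE\log E_k(t;a(Y_t))-\frac12\int\EE\log(1+e^{-\beta x}Y_tY_t')\,\nu(dx),
\end{equation}
where $Y_t'$ is an independent copy of $Y_t$. We identify it by showing that the variation of the fixed point does not contribute to its derivative, and then evaluating it at infinity. This scheme is used for Ising models in \cite{DM} and for logarithmic potentials of free convolutions in \cite[Section 2]{BKZ}.

\begin{lem}\label{lem:bethe}
We have $d\Phi_t/dt=\EE Y_t$ for $t>0$, and $\Phi_t-\log(t^k/k!)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
Fix $t$ and let $s=te^\eta$, with $|\eta|\le1$. The variable $\delta=\log(Y_s/Y_t)$ satisfies $|\delta|\le|\eta|$. Put $a=a(Y_t)$ and $\delta_i=\log(Y_{s,i}/Y_{t,i})$. The function $\theta\mapsto\log E_k(te^{\theta\eta};(a_ie^{\theta\delta_i})_i)$ is, up to a constant, the cumulant generating function of $\eta(k-|S|)+\sum_{i\in S}\delta_i$ under \eqref{eq:local}. Its second derivative is at most $k^2\eta^2$. Hence the first term in \eqref{eq:bethe} changes by
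\[
\eta t\,\EE Y_t+\EE\sum_ip_i(t;a)\delta_i+O(\eta^2)
=\eta t\,\EE Y_t+\int\EE[\sigma(e^{-\beta x}Y_tY_t')\delta]\,\nu(dx)+O(\eta^2).
\]
The logarithm in the second term changes by
\[
\sigma(e^{-\beta x}Y_tY_t')(\delta+\delta')+O(\eta^2e^{-\beta x}),
\]
where $(Y_t',\delta')$ is an independent copy of $(Y_t,\delta)$. The contributions of $\delta$ and $\delta'$ cancel the integral above. Thus $\Phi_s-\Phi_t=\eta t\,\EE Y_t+O(\eta^2)$.

For the second assertion, use $Y_t\le k/t$ and $t^k/k!\le E_k\le E_1^k/k!$. These show that $\Phi_t-\log(t^k/k!)=O(t^{-2})$.
\end{proof}

We now let $t$ tend to zero.

\begin{lem}\label{lem:moments}
All absolute moments of $\log Y_t$ and of $\log E_k(t;a(Y_t))$ are bounded uniformly for $0<t\le1$.
\end{lem}

\begin{proof}
Put $a=a(Y_t)$ and $h=\log R(t;a)$, so $h$ is distributed like $\log Y_t$. Let $\bar h$ be a median of $h$. The number of indices with $a_i>e^u$ is a Poisson variable with mean
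\[
\Lambda(u)=\beta^{-d}\,\EE(h-u)_+^d.
\]
Let $h'$ be an independent copy of $h$. Since $\sigma\ge1/2$ on $[1,\infty)$, \eqref{eq:mass} implies $\EE(h+h')_+^d\le4\beta^d$. Therefore
\begin{equation}\label{eq:tail1}
\PP(h\ge s)^2\le4(\beta/2s)^d,\qquad s>0,
\end{equation}
and $\bar h$ is bounded above. Next, $\Lambda(\bar h-s)\ge\frac12(s/\beta)^d$ for $s\ge0$. If at least two of the $a_i$ exceed $e^{\bar h-s}$, then $h<s-\bar h+\log2$ by Lemma \ref{lem:R}(2). Using $(1+\lambda)e^{-\lambda}\le2e^{-\lambda/2}$, we obtain
\begin{equation}\label{eq:tail2}
\PP(h+\bar h\ge s+\log2)\le2\exp\bigl(-\tfrac14(s/\beta)^d\bigr).
\end{equation}
We also have, for every real $u$,
\begin{equation}\label{eq:tail3}
\PP\Bigl(\sum_ia_i\ge e^u\Bigr)\le\EE\sum_i\min\{e^{-u}a_i,1\}=\int_0^\infty e^{-s}\Lambda(u-s)\,ds.
\end{equation}

Suppose that $\bar h\to-\infty$ along a sequence of values of $t$. Set $u=-\bar h-1$. By \eqref{eq:tail2}, we have $\Lambda(u-s)\le C(1+s)^d$. For fixed $s$, the Schwarz inequality and \eqref{eq:tail2} give $\Lambda(u-s)\le C_s\PP(h>u-s)^{1/2}$, which tends to zero by \eqref{eq:tail1}. So the right side of \eqref{eq:tail3} tends to zero. With probability tending to one, $E_1\le1+e^u<e^{-\bar h}$, and then $h\ge-\log E_1>\bar h$. This contradicts the choice of $\bar h$.

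Thus $\bar h$ is bounded, and \eqref{eq:tail2} bounds all moments of $h_+$. It follows that $\Lambda(u)$ decays faster than any power as $u\to+\infty$, and is $O(|u|^d)$ as $u\to-\infty$, uniformly in $t$. Now \eqref{eq:tail3} bounds all moments of $\log^+E_1$. The inequalities $h\ge-\log E_1$ and $-kh\le\log E_k\le k\log E_1$ conclude the proof.
\end{proof}

The case $k=1$ of the uniqueness assertion below is due to Shkrob \cite{Sh}.

\begin{thm}\label{thm:rde}
For $t=0$, equation \eqref{eq:rde} has a solution $Y$, unique in distribution. Let $Y'$ be an independent copy of $Y$, and set
\begin{align*}
\Phi&=\EE\log E_k(0;a(Y))-\frac12\int\EE\log(1+e^{-\beta x}YY')\,\nu(dx),\\
U&=\frac12\int x\,\EE\,\sigma(e^{-\beta x}YY')\,\nu(dx),\qquad
q=\frac12\int\EE\bigl[\sigma(e^{-\beta x}YY')^2\bigr]\,\nu(dx).
\end{align*}
These numbers are finite, and $0<q<k/2$. As $t\downarrow0$, the variables $Y_t$ converge to $Y$ in distribution, $\Phi_t\downarrow\Phi$, and $t\,\EE Y_t\to0$.
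\end{thm}

\begin{proof}
By Lemma \ref{lem:moments}, every sequence $t_m\to0$ has a subsequence along which $Y_{t_m}$ converges in distribution to a positive admissible variable $Y$. Skorokhod's representation and \eqref{eq:cont} show that $Y$ solves \eqref{eq:rde} for $t=0$. The $\nu$-integrals of $\log(1+e^{-\beta x}y)$ and of $(1+x)\sigma(e^{-\beta x}y)$ are continuous in $y$ and bounded by $C(1+\log^+y)^{d+1}$. Lemma \ref{lem:moments} then shows that $\Phi,U,q$ are finite and are the limits of the corresponding expressions for $t_m$. Since $tY_t\le k$ and $tY_t\to0$ in probability, we have $t\,\EE Y_t\to0$. The bounds on $q$ follow from $B(Y,Y)=k$, and $\Phi_t$ is monotone by Lemma \ref{lem:bethe}.

It remains to prove uniqueness. Write $TV=R(0;a(V))$. Given two solutions, consider the convex, weakly compact set of their couplings $(V,W)$. Attaching independent copies of $(V,W)$ to the same Poisson points produces a new coupling $(TV,TW)$. This map is continuous by \eqref{eq:cont}, so it has a fixed point $(V,W)$ by the Schauder--Tychonoff theorem. Set $V_-=\min\{V,W\}$ and $V_+=\max\{V,W\}$. Monotonicity gives
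\[
TV_-\ge\max\{TV,TW\}\stackrel{\rm law}{=}V_+,\qquad
TV_+\le\min\{TV,TW\}\stackrel{\rm law}{=}V_-.
\]
Applying \eqref{eq:mass} twice, we find
\[
k=B(V_-,TV_-)\ge B(V_-,V_+)\ge B(TV_+,V_+)=k.
\]
Since $\sigma$ is strictly increasing, $TV_-=\max\{TV,TW\}$ almost surely.

If both $V<W$ and $V>W$ had positive probability, then almost surely each inequality would occur at some Poisson point. Strict monotonicity would give $TV_->\max\{TV,TW\}$, a contradiction. We may thus assume that $V\le W$ almost surely. Then $TV\ge TW$. Since $(TV,TW)$ is distributed like $(V,W)$, we conclude that $V=W$.
\end{proof}

\section{The calculation of the free energy}

We treat four models at once.

\begin{defn}\label{def:models}
A \emph{model} is a graph $K$, an integer $k$, and a family $\mathcal H$ of spanning $k$-regular subgraphs of $K$, chosen from the following list.
\begin{enumerate}
\item $K=K_n$, $k=2$, and $\mathcal H$ consists of the Hamilton cycles.
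\item $K=K_n$ with $n$ even, $k=1$, and $\mathcal H$ consists of the perfect matchings.
\item $K=K_{n,n}$, $k=1$, and $\mathcal H$ consists of the directed tours, that is, the perfect matchings given by permutations with a single cycle.
\item $K=K_{n,n}$, $k=1$, and $\mathcal H$ consists of all perfect matchings.
\end{enumerate}
We denote by $N\in\{n,2n\}$ the number of vertices of $K$. The quantities $x_e$, $w_e$, $Z_n$ and $\mu_n$ are defined as in the introduction, with $H\in\mathcal H$.
\end{defn}

We say that an event holds \emph{with high probability} if its probability tends to one as $n\to\infty$. We write $o_P(1)$ for a quantity that tends to zero in probability. By \eqref{eq:law}, we have $n\PP(x_e\le x)\le Cx^d$ for all $x$. Consequently, for every $c>0$,
\begin{equation}\label{eq:disorder}
\sup_nn\,\EE e^{-cx_e}<\infty,\qquad
\lim_{L\to\infty}\sup_nn\,\EE[e^{-cx_e};x_e>L]=0.
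\end{equation}
In particular, the sums $\sum_{e\ni v}w_e$ have bounded second moments. Also, $\sum_ew_e\le CN$ with high probability, because this sum has mean and variance $O(N)$.

Let $G\subset K$ be the spanning subgraph formed by the edges with $x_e\le\log n$. Its mean degree is $O((\log n)^d)$. A first moment count shows that, for fixed $r$, the ball of radius $r$ in $G$ is a tree for all but $No_P(1)$ centers.

Given $t>0$, a spanning subgraph $\Gamma\subset K$ and positive weights $w'$, set
\begin{equation}\label{eq:soft}
Z_t(\Gamma,w')=\sum_Fw'(F)\prod_v\frac{t^{k-\deg_Fv}}{(k-\deg_Fv)!}.
\end{equation}
The sum is over the edge sets $F\subset\Gamma$ of maximal degree at most $k$. Clearly $Z_n\le Z_t(K,w)$. Adding an edge $e$ to $F$ multiplies its term by at most $4w'_e/t^2$. Hence, for $\Gamma_0\subset\Gamma$,
\begin{equation}\label{eq:add}
0\le\log Z_t(\Gamma,w')-\log Z_t(\Gamma_0,w')\le\frac4{t^2}\sum_{e\in\Gamma\setminus\Gamma_0}w'_e.
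\end{equation}
We denote by $\pi^{w'}$ the probability measure proportional to the terms of $Z_t(G,w')$, and write $\pi^{w'}_e=\pi^{w'}(e\in F)$. For the same reason,
\begin{equation}\label{eq:contain}
\pi^{w'}(A\subset F)\le\prod_{e\in A}\frac{4w'_e}{t^2}.
\end{equation}

The finite analogue of \eqref{eq:rde} concerns numbers $y_{u\to v}\in[0,k/t]$ indexed by the oriented edges of $G$. With $a_v=(w'_{uv}y_{u\to v})_{u\sim v}$, it reads
\begin{equation}\label{eq:bp}
y_{v\to u}=R(t;a_v^{(u)}).
\end{equation}
A solution exists by Brouwer's theorem, and it is positive. We choose one for each $w'$, and set
\[
p_{uv}^{w'}=\sigma(w'_{uv}y_{u\to v}y_{v\to u})=p_u(t;a_v).
\]
We omit the superscripts when $w'=w$. Let $y^r$ be the iterates of \eqref{eq:bp} starting at $y^0=0$, and let $a_v^r$ be the corresponding families. By monotonicity, the intervals with endpoints $y^r_{u\to v}$ and $y^{r+1}_{u\to v}$ are nested and contain $y_{u\to v}$.

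We need an estimate that is uniform in the weights. Set $W_v=\sum_{u\sim v}w'_{uv}$ and $\|y\|=N^{-1}\sum_{(u,v)}w'_{uv}|y_{u\to v}|$.

\begin{lem}\label{lem:iterates}
Given $t,C_0,\varepsilon>0$, there is $r_0$ such that $\|y^{r+1}-y^r\|\le\varepsilon$ whenever $r\ge r_0$ and $N^{-1}\sum_v(1+W_v)^2\le C_0$.
\end{lem}

\begin{proof}
The function $b(y,y')=N^{-1}\sum_{(u,v)}\sigma(w'_{uv}y_{u\to v}y'_{v\to u})$ is symmetric. Lemma \ref{lem:R}(3) gives $b(y^r,y^{r+1})=k-tN^{-1}\sum_vR(t;a_v^r)$. For even $r$, we deduce that
\[
\frac tN\sum_v\bigl(R(t;a_v^r)-R(t;a_v^{r+1})\bigr)
=b(y^{r+1},y^{r+2})-b(y^{r+1},y^r)\le\frac kt\|y^{r+2}-y^r\|.
\]
The even iterates increase, so the sum of $\|y^{r+2}-y^r\|$ over even $r$ is at most $kC_0/t$. Given $m$, there is therefore an even $r<2m$ for which the right side is at most $k^2C_0/(t^2m)$.

By Lemma \ref{lem:R}(1), the summand indexed by $v$ is at least
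\[
\frac{t^2}{2(t+kW_v/t)^4}\|a_v^{r+1}-a_v^r\|_1.
\]
We also have $\|a_v^{r+1}-a_v^r\|_1\le kW_v/t$. Separating the vertices according to whether $W_v\le D$, we obtain
\[
\|y^{r+1}-y^r\|\le\frac{C(t,C_0,D)}m+\frac{kC_0}{tD}.
\]
Choose first $D$ and then $m$. The left side is nonincreasing in $r$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:marginals}
For fixed $t>0$,
\[
\sup_{0<w'\le3w}\frac1N\sum_{e\in G}|\pi_e^{w'}-p_e^{w'}|=o_P(1).
\]
\end{lem}

\begin{proof}
Suppose that the ball of radius $r+1$ about $v$ is a tree, and condition on the edges of $F$ outside this ball. For a vertex $u\ne v$ of the ball, consider the total weight of the subtree below $u$, first when the edge from $u$ to its parent is used (not counting the weight of that edge) and then when it is not. Call the ratio $\tilde y_u$. If $u$ is at distance $r+1$ from $v$ and can accept $j$ more edges, then $\tilde y_u=j/t$. This lies between $y^0=0$ and $y^1=k/t$. At the other vertices, the ratios obey the recursion \eqref{eq:bp}. Thus $\tilde y_u$ lies between $y^r_{u\to v}$ and $y^{r+1}_{u\to v}$ for $u\sim v$.

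The conditional law of the edges of $F$ at $v$ is \eqref{eq:local} with $a_u=w'_{uv}\tilde y_u$. Lemma \ref{lem:R}(4) now gives
\[
\sum_{e\ni v}|\pi_e^{w'}-p_e^{w'}|\le\frac8t\|a_v^{r+1}-a_v^r\|_1.
\]
At each of the remaining $No_P(1)$ vertices, the left side is at most $2k$. Sum over $v$ and apply Lemma \ref{lem:iterates}.
\end{proof}

Now take $w'=w$. For each $v$, list the edges of $G$ at $v$ in order of increasing length. Let $S_v\in[0,\infty]^{\mathbb N}\times\ell^1$ consist of the sequence of these lengths and the sequence $a_v$, completed by $\infty$ and by $0$, respectively.

\begin{lem}\label{lem:locallimit}
For fixed $t>0$, the measures $N^{-1}\sum_v\delta_{S_v}$ converge weakly, in probability, to the distribution of $((x_i)_i,a(Y_t))$.
\end{lem}

\begin{proof}
We use the standard local approximation of the mean field model; see \cite{AS} and \cite[Section 2.3]{W2}. Fix $L$ and $r$, and retain only the edges of length at most $L$. Since $n\PP(x_e\le x)\to x^d$, the balls of radius $r+1$ about two independent uniform vertices converge in distribution, along with their edge lengths, to two independent copies of the corresponding ball in $\mathcal T$. Computing means and variances gives the assertion for the $r$th iterates on the truncated graphs.

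By Lemma \ref{lem:R}(1), restoring the longer edges changes $a_v^r$ in $\ell^1$ norm by at most $C(t,r)\sum_\gamma w(\gamma)$. Here $\gamma$ ranges over the nonbacktracking walks from $v$ with at most $r+1$ edges whose last edge is longer than $L$. When the ball about $v$ is a tree, these walks are paths. By \eqref{eq:disorder}, the expected sum over such paths tends to zero as $L\to\infty$, uniformly in $n$. The same estimate holds on $\mathcal T$. This proves the assertion for the $r$th iterates on $G$. Now let $r\to\infty$, using Lemma \ref{lem:iterates} and Proposition \ref{prop:tree}.
\end{proof}

\begin{prop}\label{prop:soft}
For every $t>0$, the following limits hold in probability:
\[
\frac1N\log Z_t(G,w)\to\Phi_t,\qquad
\frac1N\log Z_t(K,w)\to\Phi_t,\qquad
k-\frac2N\sum_e\pi_e\to t\,\EE Y_t.
\]
\end{prop}

\begin{proof}
We have $k-2N^{-1}\sum_ep_e=tN^{-1}\sum_vR(t;a_v)$, so the third limit follows from Lemmas \ref{lem:marginals} and \ref{lem:locallimit}. Its left side equals $N^{-1}t\,\partial_t\log Z_t(G,w)$ and lies in $[0,k]$. Integration and Lemma \ref{lem:bethe} give
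\[
\frac1N\log Z_{t'}(G,w)-\frac1N\log Z_t(G,w)\to\Phi_{t'}-\Phi_t,\qquad t'>t.
\]
Apply \eqref{eq:add} with $\Gamma_0$ having no edges. With high probability, $N^{-1}\log Z_{t'}(G,w)$ is within $C/t'^2$ of $\log(t'^k/k!)$. Letting $t'\to\infty$ yields the first limit. The second follows from \eqref{eq:add} and \eqref{eq:disorder}.
\end{proof}

To pass from \eqref{eq:soft} to $Z_n$, we must join the components of $F$. Joining endpoints directly is too expensive when $d\le1$, so we exchange several arcs at a time. In the next lemma, a single node counts as a path.

\begin{lem}\label{lem:rewire}
Fix $\gamma\ge2$, $\varepsilon>0$ and an even integer $j\ge2\gamma$. Put $\varepsilon_r=3\varepsilon/(\pi^2r^2)$. On a set of $M$ nodes, let $\zeta^r_{uv}$, $u\ne v$, $r\ge1$, be independent exponential variables with rates $\varepsilon_r$. Suppose that the nodes are partitioned into $m$ directed paths, where $1\le m\le M/(8j2^j)$.

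Then a directed Hamilton cycle can be obtained by at most $jm$ deletions and at most $(j+1)m$ insertions of arcs. The arcs are inserted in rounds $r=1,2,\dots$, and
\[
\EE\sum_r\ \sum_{uv\text{ inserted in round }r}(M\zeta^r_{uv})^\gamma\le C\sqrt{Mm},
\]
where $C$ depends only on $\gamma,\varepsilon,j$.
\end{lem}

\begin{proof}
Suppose that $m_r\ge1$ paths are present at the start of round $r$, so $m_1=m$. We arrange them in a row, which orders the nodes linearly, and choose $s$ \emph{sources} and $2s-1$ \emph{targets} as follows.

If $m_r\ge6$, set $s=\lfloor m_r/6\rfloor$. Of the $3s-1$ shortest paths, put $s$ at the beginning of the row and $2s-1$ at the end. The sources are the last nodes of the former paths, and the targets are the first nodes of the latter. The paths in between contain at least $M/2-m_r\ge M/4$ arcs, which we call \emph{available}.

If $m_r\le5$, set $s=1$ and use any arrangement. The source is the last node in the row, the target is the first node, and all arcs are available.

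In both cases, choose blocks $\mathcal B_1,\dots,\mathcal B_j$ of available arcs, in this order along the row, each containing $A=\lfloor M/(4j)\rfloor$ arcs. A \emph{chain} consists of a source $u$, arcs $(c_l,c_l')\in\mathcal B_l$ for $1\le l\le j$, and a target $v$. To apply the chain, delete these $j$ arcs and insert
\[
(u,c_1'),\ (c_1,c_2'),\ \dots,\ (c_{j-1},c_j'),\ (c_j,v).
\]
We shall apply $s$ chains with no source, arc or target in common. All indegrees and outdegrees then remain at most one.

When $m_r\ge6$, every inserted arc points forward in the row. No cycle is created, and $m_r-s$ paths remain. When $m_r\le5$, join consecutive paths by $m_r-1$ temporary arcs. The deletions cut the row into segments numbered $0,\dots,j$, and the insertions connect segment $l$ to segment $l+2$ modulo $j+1$. Since $j+1$ is odd, the result is a Hamilton cycle. If $m_r=1$, we are done. Otherwise, removing the temporary arcs leaves $m_r-1$ paths. Thus $m_{r+1}=m_r-s\le\frac{11}{12}m_r$ in all cases, and $m$ chains are applied in total.

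We now choose the chains. Set $b=\lfloor\frac12(A/s)^{1/j}\rfloor$. The hypothesis on $m$ gives $A/s\ge2^j$, so
\[
b\ge1,\qquad A/4^j\le sb^j\le A/2.
\]
Treat the sources one at a time. For a source $u$, select the $b$ previously unselected arcs $(c,c')\in\mathcal B_1$ with the smallest values of $\zeta^r_{uc'}$. Continue in the same way from the tail $c$ of each selected arc to the next block. This produces a tree with $b^j$ leaves in $\mathcal B_j$. Finally, minimize $\zeta^r_{cv}$ over the tails $c$ of these leaves and the unused targets $v$. The minimizing pair determines a chain.

At most $A/2$ arcs of any block are selected in the round, and at least $s$ targets are unused at each final step. No variable is examined twice, because no node serves twice as a tail. All choices depend only on the relative order of the variables examined at each step, and this order is independent of their order statistics. Condition on all the choices. Each of the first $j$ inserted arcs of a chain has a value bounded by a sum of $b$ exponential variables with rates at least $\varepsilon_rA/2$. The value of the last arc is exponential with rate at least $\varepsilon_rsb^j\ge\varepsilon_rA/4^j$. Each inserted arc therefore satisfies
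\[
\EE(M\zeta^r)^\gamma\le Cr^{2\gamma}b^\gamma\le Cr^{2\gamma}(M/s)^{1/2}.
\]
Round $r$ contributes at most $Cr^{2\gamma}\sqrt{Mm_r}$, and $m_r\le(11/12)^{r-1}m$. Summing over $r$ proves the lemma.
\end{proof}

We can now prove the main result of this section. For model (4), it recovers the theorem of \cite{Sh}.

\begin{thm}\label{thm:free}
In each model of Definition \ref{def:models}, and for all $d>0$ and $\beta>0$,
\[
\frac1N\log Z_n\to\Phi\quad\text{in probability}.
\]
\end{thm}

\begin{proof}
The upper bound follows from $Z_n\le Z_t(K,w)$, Proposition \ref{prop:soft} and Theorem \ref{thm:rde}. It suffices to prove the lower bound in models (1)--(3), since model (4) has a larger partition function than model (3). Observe that $\Phi=\Phi(\beta)$ is convex, hence continuous. Indeed, each $\Phi_t$ is a limit of convex functions of $\beta$, and $\Phi_t\to\Phi$.

\emph{Splitting the randomness.} Write $\ell_e=\Psi(\xi_e)$, where the $\xi_e$ are independent exponential variables of rate one and $\Psi$ is nondecreasing. By \eqref{eq:law}, there is $\xi_*>0$ such that $\Psi(\xi)\le2\xi^{1/d}$ for $\xi\le\xi_*$. Fix $\varepsilon\in(0,1)$. Since $2\sum_r\varepsilon_r=\varepsilon$, we may represent $\xi_e$ as the minimum of independent exponential variables: one variable $\xi_e^0$ of rate $1-\varepsilon$, and two variables of rate $\varepsilon_r$ for each $r$. We refer to the latter as the \emph{reserve}.

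The weights $w^0_e=\exp(-\beta n^{1/d}\Psi(\xi_e^0))$ satisfy $w^0\le w$. The lengths $(1-\varepsilon)^{1/d}\Psi(\xi_e^0)$ satisfy \eqref{eq:law}, and $w^0$ are their weights at inverse temperature $\beta_\varepsilon=(1-\varepsilon)^{-1/d}\beta$. Let $Z_t^0$ and $\pi^0$ be the partition function \eqref{eq:soft} and the probability measure for this model, on its graph of short edges. They are independent of the reserve.

\emph{Reduction to paths.} We associate to each configuration $F$ a system of directed paths on $M$ nodes, where $N/2\le M\le N$.

In models (1) and (3), the nodes are $1,\dots,n$, and $F$ is a union of paths and cycles. We delete one edge from each cycle, and in model (1) we orient the resulting paths. In model (2), we complete $F$ arbitrarily to a perfect matching $\{\{u_i,v_i\}:i\in\mathbb Z/M\mathbb Z\}$, where $M=n/2$. We identify an arc $(i,i')$ with the edge $\{u_i,v_{i'-1}\}$. Then $F$ is a subset of the cycle formed by the arcs $(i,i+1)$.

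In every case, a directed Hamilton cycle on the nodes defines an element of $\mathcal H$. At most two arcs correspond to the same edge, so the reserve supplies the variables required by Lemma \ref{lem:rewire}. The number of paths is
\[
m(F)=\tfrac12kN-|F|+c(F),
\]
where $c(F)$ is the number of cycles, taken to be zero in model (2). If $m(F)=0$, then $F\in\mathcal H$ and no change is needed.

For fixed $t$ and $l$, \eqref{eq:contain} and \eqref{eq:disorder} show that the expected number of cycles of length at most $l$ is bounded in $n$. There are at most $N/l$ longer cycles. By Proposition \ref{prop:soft}, the $\pi^0$-mean of $m(F)/N$ is therefore $\frac12t\,\EE Y_t+o_P(1)$, with $Y_t$ calculated at $\beta_\varepsilon$. Given a small $\delta>0$, we can thus fix $t\le1$ so that, with high probability,
\[
\pi^0(m(F)\le\delta M)\ge\tfrac12.
\]

\emph{Completion.} Take $\gamma=\max\{2,1/d\}$ and an even $j\ge2\gamma$. For each $F$ with $m(F)\le\delta M$, Lemma \ref{lem:rewire} produces an element $H(F)\in\mathcal H$. Constants below may depend on $\varepsilon$, but not on $\delta$ or $t$. Markov's inequality shows that, with probability $1-O(M^{1-\gamma})$, all inserted arcs have $\zeta\le\xi_*$. On this event, their lengths satisfy $x_e\le C(1+(M\zeta)^\gamma)$.

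Call such an $F$ \emph{good} if $\LL(H(F)\setminus F)\le\delta^{1/4}N$. By the lemma, each $F$ fails to be good with probability at most $C\delta^{1/4}+o(1)$ over the reserve. Another application of Markov's inequality shows that
\begin{equation}\label{eq:good}
\pi^0(F\text{ is good})\ge\tfrac14
\end{equation}
with probability at least $1-C\delta^{1/4}-o(1)$.

Let $F$ be good, and put $H=H(F)$. The sets $D=F\setminus H$ and $D'=H\setminus F$ have at most $\delta'N$ elements, where $\delta'=(j+1)\delta$. Moreover,
\[
w^0(F)\le w(F)\le e^{\beta\delta^{1/4}N}w(H)w(D),
\]
and $(H,D,D')$ determines $F$. Given $H$, there are at most $\delta^{-\delta'N}(1+\delta)^N$ choices for $D'$. Similarly,
\[
\sum_{|D|\le\delta'N}w(D)\le\delta^{-\delta'N}\prod_e(1+\delta w_e)\le\delta^{-\delta'N}e^{C\delta N}
\]
with high probability. The vertex factors in \eqref{eq:soft} are at most one because $t\le1$. Thus \eqref{eq:good} implies
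\[
\tfrac14Z_t^0\le\sum_{F\text{ good}}w^0(F)\le
Z_n\exp\Bigl(N\bigl(\beta\delta^{1/4}+2\delta'\log(1/\delta)+C\delta\bigr)\Bigr).
\]
By Proposition \ref{prop:soft}, $N^{-1}\log Z_t^0$ converges to $\Phi_t(\beta_\varepsilon)\ge\Phi(\beta_\varepsilon)$. Letting $n\to\infty$, then $\delta\to0$, and finally $\varepsilon\to0$ gives the lower bound.
\end{proof}

\section{Concentration properties of $\mu_n$}

The results of this section hold in all four models, for all $d>0$ and $\beta>0$.

\subsection{Linear statistics}

Recall that the numbers $p_e=p_e^w$ depend on $t$. We set $p_e=0$ for $e\notin G$, and write $f(H)=\sum_{e\in H}f_e$.

\begin{thm}\label{thm:linear}
For every $\eta>0$, there exist $c,t_0>0$ with the following property. For each $t\in(0,t_0]$, with high probability, the inequality
\[
\mu_n\Bigl(\Bigl|f(H)-\sum_ef_ep_e\Bigr|>\eta N\Bigr)\le e^{-cN}
\]
holds simultaneously for all functions $f$ from the edges of $K$ to $[-1,1]$.
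\end{thm}

The function $f$ may depend on the edge lengths, and it may be the indicator of another tour. The proof rests on the following inequality, in which the constant does not depend on $t$.

\begin{lem}\label{lem:stable}
Let $t>0$, let $a,a'$ be finite families of positive numbers with the same index set, and put $p=p(t;a)$ and $p'=p(t;a')$. Let $\kappa$ be the third largest of the numbers $p_i(1-p_i)$, with $\kappa=0$ if there are fewer than three indices. Then
\begin{equation}\label{eq:stable}
\sum_i(p_i'-p_i)\left(\log\frac{a_i'}{a_i}-\log\frac{R(t;a'^{(i)})}{R(t;a^{(i)})}\right)
\ge\frac{\kappa^2}{400}\|p'-p\|_1^2.
\end{equation}
\end{lem}

\begin{proof}
The distributions \eqref{eq:local} form an exponential family that charges the empty set and all singletons. Hence the map from $(\log a_i)_i$ to $p$ is a diffeomorphism onto a convex open set. Its derivative is the covariance matrix $\Sigma$ of the indicators $1_{i\in S}$. Let $D$ be the diagonal part of $\Sigma$, with entries $D_i=p_i(1-p_i)$, and let $\Delta=p'-p$. Since
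\[
\log R(t;a^{(i)})=\log\frac{p_i}{1-p_i}-\log a_i,
\]
the left side of \eqref{eq:stable} equals
\begin{equation}\label{eq:hessian}
\int_0^1\Delta^T(2\Sigma^{-1}-D^{-1})\Delta\,ds,
\end{equation}
where the matrices are evaluated at the point with marginals $p+s\Delta$.

We work at a fixed point of this segment. For $i\ne j$, let $P_{00},P_{01},P_{10},P_{11}$ be the joint distribution of the two indicators, and set
\[
c_{ij}=-\Sigma_{ij}=P_{10}P_{01}-P_{11}P_{00}.
\]
If $k=1$, then $P_{11}=0$. If $k=2$, the inequality $E_2\le E_1^2/2$, applied with $a_i,a_j$ omitted, gives $P_{11}P_{00}\le\frac12P_{10}P_{01}$. In particular $c_{ij}\ge0$. Thus $P_{10}\ge p_i(1-p_j)$ and $P_{01}\ge p_j(1-p_i)$, and
\[
c_{ij}\ge\tfrac12P_{10}P_{01}\ge\tfrac12D_iD_j.
\]
Lemma \ref{lem:R} also gives $\sum_j\Sigma_{ij}=a_i\,\partial_{a_i}(k-tR)\ge0$, that is, $D_i\ge\sum_{j\ne i}c_{ij}$. For every real vector $z$, it follows that
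\[
z^T(2D-\Sigma)z\ge\sum_{i<j}c_{ij}(z_i+z_j)^2\ge\tfrac12Q(z),\qquad
Q(z)=\sum_{i<j}D_iD_j(z_i+z_j)^2.
\]
The matrix $X=D^{-1/2}\Sigma D^{-1/2}$ therefore has spectrum in $(0,2]$, so $2X^{-1}-1\ge\frac12(2-X)$. We conclude that the integrand in \eqref{eq:hessian} is at least $Q/4$, where $Q=Q(z)$ and $z=D^{-1}\Delta$.

Suppose that $\kappa>0$ and $s\le1/2$. By concavity of $p(1-p)$, there are three indices, say $1,2,3$, with $D_i\ge\kappa/2$. The three sums $z_i+z_j$ formed with these indices have absolute value at most $2\sqrt Q/\kappa$. Hence $|z_1|\le3\sqrt Q/\kappa$. We also have $\sum_{i\ne1}D_i(z_i+z_1)^2\le2Q/\kappa$, as well as $\sum_iD_i\le2$ and $\kappa\le1/4$. The Schwarz inequality gives
\[
\|\Delta\|_1\le|z_1|\sum_iD_i+\sum_{i\ne1}D_i|z_i+z_1|
\le\frac{6\sqrt Q}\kappa+2\sqrt{\frac Q\kappa}\le\frac{7\sqrt Q}\kappa.
\]
Thus \eqref{eq:hessian} is at least $\kappa^2\|\Delta\|_1^2/392$.
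\end{proof}

Let $\kappa_v$ be the number $\kappa$ of the lemma for the family $a_v$ associated with the weights $w$.

\begin{prop}\label{prop:stable}
Suppose that $w'_e=w_ee^{g_e}$, where $|g_e|\le\lambda$. For all $t>0$ and $\kappa>0$,
\[
\sum_e|p_e^{w'}-p_e|\le2\,\#\{v:\kappa_v\le\kappa\}+\frac{20\sqrt\lambda}\kappa N.
\]
\end{prop}

\begin{proof}
Let $y,y'$ be the solutions of \eqref{eq:bp} for $w,w'$. Put $\Delta_e=p_e^{w'}-p_e$ and $\Delta(v)=\sum_{e\ni v}|\Delta_e|\le4$. At a vertex $v$, the left side of \eqref{eq:stable} is
\[
\sum_{u\sim v}\Delta_{uv}\left(g_{uv}+\log\frac{y'_{u\to v}}{y_{u\to v}}-\log\frac{y'_{v\to u}}{y_{v\to u}}\right).
\]
The logarithms cancel when we sum over $v$. Hence
\[
\frac1{400}\sum_v\kappa_v^2\Delta(v)^2\le2\sum_eg_e\Delta_e\le4\lambda N.
\]
By the Schwarz inequality, the vertices with $\kappa_v>\kappa$ contribute at most $40N\sqrt\lambda/\kappa$ to $\sum_v\Delta(v)=2\sum_e|\Delta_e|$.
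\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
The number $\kappa_v$ is at least the minimum of $p_e(1-p_e)$ over the three shortest edges at $v$. By Lemma \ref{lem:locallimit}, the empirical distribution of this minimum converges to the law of
\[
\min_{i\le3}p_i(1-p_i),\qquad p_i=p_i(t;a(Y_t)).
\]
As $t\downarrow0$, Theorem \ref{thm:rde} and \eqref{eq:cont} show that this variable converges in distribution to the same expression with $p_i=p_i(0;a(Y))$. The limit is almost surely positive. There are therefore $\kappa,t_1>0$ such that, for each $t\le t_1$, with high probability $\#\{v:\kappa_v\le\kappa\}\le\eta N/20$.

Choose $\lambda\in(0,1]$ with $20\sqrt\lambda/\kappa\le\eta/10$. Then choose $t_0\le t_1$ with $\Phi_{t_0}-\Phi\le\lambda\eta/5$, and fix $t\le t_0$. In the following estimates, the errors are uniform in $f$. By \eqref{eq:add}, Proposition \ref{prop:soft} and Theorem \ref{thm:free},
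\begin{align*}
\log\sum_H\mu_n(H)e^{\lambda f(H)}
&\le\log Z_t(K,we^{\lambda f})-\log Z_n\\
&\le\log Z_t(G,we^{\lambda f})-\log Z_t(G,w)+\bigl(\lambda\eta/5+o_P(1)\bigr)N\\
&=\int_0^\lambda\sum_{e\in G}f_e\pi_e^{we^{sf}}\,ds+\bigl(\lambda\eta/5+o_P(1)\bigr)N.
\end{align*}
Lemma \ref{lem:marginals} and Proposition \ref{prop:stable} bound the integrand by $\sum_ef_ep_e+(\eta/5+o_P(1))N$. With high probability, we thus have
\[
\sum_H\mu_n(H)\exp\Bigl(\lambda f(H)-\lambda\sum_ef_ep_e\Bigr)\le e^{\lambda\eta N/2}
\]
for all $f$. Apply Markov's inequality to $f$ and to $-f$, and take $c=\lambda\eta/4$.
\end{proof}

\begin{cor}
For every $\eta>0$ and all sufficiently small $t>0$, with high probability,
\[
\sum_e|\mu_n(e\in H)-p_e|\le\eta N.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:linear}, with $\eta/2$ in place of $\eta$, to the sign of $\mu_n(e\in H)-p_e$. The deviation is always at most $2N$.
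\end{proof}

\subsection{The overlap and the length}

The first inequality below is the assertion of replica symmetry.

\begin{thm}\label{thm:overlap}
For every $\eta>0$, there is $c>0$ such that, with high probability,
\[
(\mu_n\otimes\mu_n)\bigl(\bigl||H\cap H'|-qN\bigr|>\eta N\bigr)\le e^{-cN}
\]
and
\[
\mu_n\bigl(|\LL(H)-UN|>\eta N\bigr)\le e^{-cN}.
\]
\end{thm}

\begin{proof}
Let $g$ be a bounded continuous function on $[0,\infty]\times[0,1]$. By Lemma \ref{lem:R}(4), the sum $\sum_{e\ni v}g(x_e,p_e)p_e$ is a bounded continuous function of $S_v$. Lemma \ref{lem:locallimit} and the Mecke formula give
\begin{equation}\label{eq:edges}
\frac1N\sum_eg(x_e,p_e)p_e\to\frac12\int\EE[g(x,\rho_t)\rho_t]\,\nu(dx),\qquad
\rho_t=\sigma(e^{-\beta x}Y_tY_t'),
\end{equation}
in probability. As in the proof of Theorem \ref{thm:rde}, the right side converges as $t\downarrow0$ to the corresponding expression for $Y$.

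Fix a small $t$. Apply Theorem \ref{thm:linear} first to the indicator of $H'$, for every $H'$, and then to $f_e=p_e$. Outside a set of exponentially small $\mu_n\otimes\mu_n$ measure,
\[
\Bigl||H\cap H'|-\sum_{e\in H'}p_e\Bigr|\le\frac{\eta N}3,\qquad
\Bigl|\sum_{e\in H'}p_e-\sum_ep_e^2\Bigr|\le\frac{\eta N}3.
\]
By \eqref{eq:edges}, $\sum_ep_e^2$ is within $\eta N/3$ of $qN$ with high probability. This proves the first inequality.

For the second, we first remove the long edges. Let $w'_e=w_e^{1/2}$ if $x_e>L$, and $w'_e=w_e$ otherwise. By Markov's inequality and \eqref{eq:add},
\begin{align*}
\mu_n\Bigl(\sum_{e\in H,\,x_e>L}x_e>\frac{\eta N}2\Bigr)
&\le e^{-\beta\eta N/4}\frac{Z_t(K,w')}{Z_n}\\
&\le e^{-\beta\eta N/4}\frac{Z_t(K,w)}{Z_n}\exp\Bigl(\frac4{t^2}\sum_{x_e>L}w_e^{1/2}\Bigr).
\end{align*}
Choose $t$ so that $\Phi_t-\Phi<\beta\eta/16$. The last sum has variance $O(N)$. By \eqref{eq:disorder}, for large $L$ the last exponent is at most $\beta\eta N/16$ with high probability. The right side is then at most $e^{-\beta\eta N/8}$.

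Increase $L$ so that replacing $x$ by $\min\{x,L\}$ in the definition of $U$ changes it by less than $\eta/4$. Now apply Theorem \ref{thm:linear} and \eqref{eq:edges}, with a new and sufficiently small value of $t$, to $f_e=\min\{x_e,L\}/L$.
\end{proof}

\section{Examples}

\begin{example}
\textbf{The edges of a Gibbs tour.} Take $k=2$, and let $Y$ solve \eqref{eq:tsp}. Theorem \ref{thm:linear} and \eqref{eq:edges} show that the empirical distribution of the $n$ edge lengths in a Gibbs tour converges to the probability measure
\[
\frac12\,\EE\left[\frac{e^{-\beta x}YY'}{1+e^{-\beta x}YY'}\right]\nu(dx).
\]
Its mean is $U$. Integration by parts in the second term of $\Phi$ gives the shorter formula
\[
\Phi=\EE\log\sum_{i<j}a_ia_j-\frac\beta dU.
\]
\end{example}

\begin{example}
\textbf{Two-factors.} Let $\mathcal H$ be any family of spanning $2$-regular subgraphs of $K_n$ that contains all tours. Its partition function lies between that of the tours and $Z_t(K,w)$, so Theorem \ref{thm:free} holds for $\mathcal H$. Section 4 uses only that theorem and the regularity of the members of $\mathcal H$. Thus the constraint of having a single cycle does not affect $\Phi$, $U$ or $q$.
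\end{example}

\begin{example}
\textbf{Matchings and directed tours.} Take $k=1$ and $d=1$. The cavity equation states that $1/Y$ is distributed like $\sum_ie^{-\beta x_i}Y_i$. Define a function $\mathcal G$ by $e^{-\mathcal G(l)}=\EE\exp(-e^l/Y)$. The exponential formula for Poisson processes gives
\[
\mathcal G(l)=\EE\int_0^\infty\bigl(1-\exp(-e^{l-\beta x}Y)\bigr)\,dx.
\]
We insert the Bessel function identity
\[
1-e^{-sY}=\int_0^\infty\sqrt{s/v}\,J_1(2\sqrt{sv})\,e^{-v/Y}\,dv
\]
and integrate in $x$ for fixed $Y$. Since $1-J_0\ge0$, we may then take expectations under the integral, and we obtain
\[
\mathcal G(l)=\frac1\beta\int_{\mathbb R}\bigl(1-J_0(2e^{(l+y)/2})\bigr)e^{-\mathcal G(y)}\,dy.
\]
Up to normalization, this is the finite temperature equation derived for the complete graph in \cite{MP85}. The same solution governs directed tours, for which $n^{-1}\log Z_n\to2\Phi$.
\end{example}

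\section{Application to the enumeration of tours}

The replica symmetric solution of a disordered system often predicts a negative entropy at low temperature, and this signals its failure. We show that, in the present models, the predicted entropy does count configurations. The analogous count for assignments is in \cite{Sh}. We write $U(\beta)$ for the constant $U$ of Theorem \ref{thm:rde}.

\begin{thm}
In each model of Definition \ref{def:models}, the function $\Phi$ is continuously differentiable on $(0,\infty)$, and $\Phi'(\beta)=-U(\beta)$. Given $\eta>0$, let $\mathcal N$ be the number of $H\in\mathcal H$ such that $|\LL(H)-U(\beta)N|\le\eta N$. Then
\[
\Bigl|\frac1N\log\mathcal N-\Phi(\beta)-\beta U(\beta)\Bigr|\le\beta\eta+o_P(1).
\]
In particular, $\Phi(\beta)+\beta U(\beta)\ge0$ for all $\beta>0$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:overlap}, the configurations counted by $\mathcal N$ carry at least half of $Z_n$ with high probability. Each has weight within a factor $e^{\beta\eta N}$ of $e^{-\beta U(\beta)N}$. Theorem \ref{thm:free} then gives the estimate for $\mathcal N$, and the last assertion follows by letting $\eta\to0$. Evaluating the weights of the same configurations at $\beta'$, we obtain
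\[
\Phi(\beta')\ge\Phi(\beta)-(\beta'-\beta)U(\beta).
\]
Thus $-U(\beta)$ is a subgradient of the convex function $\Phi$. In particular, $U$ is locally bounded.

It remains to show that $U$ is continuous. Fix $\beta$ and $\eta$, and let $c$ be given by Theorem \ref{thm:overlap}. Suppose that $\beta'\in[\beta/2,2\beta]$ and $|U(\beta')-U(\beta)|>2\eta$. The configurations with $|\LL(H)-U(\beta')N|\le\eta N$ have Gibbs probability at least $1/2$ at $\beta'$. Their Gibbs probability at $\beta$ is therefore at least
\[
\exp\bigl(-N(C|\beta'-\beta|+o_P(1))\bigr),
\]
where $C$ depends only on $\beta$, $d$ and $\eta$. By Theorem \ref{thm:overlap}, it is also at most $e^{-cN}$. Hence $|\beta'-\beta|\ge c/C$, which proves continuity at $\beta$.
\end{proof}

There is thus no first order phase transition at any positive temperature. We do not address whether $\Phi$ is real-analytic.

\end{document}
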